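# The second derivative of the stable norm on the two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth Finsler metric on the two-torus we compute the second derivative of the stable norm away from its corners. It has no singular continuous part, and its density is the reciprocal of a weighted integral of the cube of the density of the Mather measure. This gives a necessary and sufficient condition for strong convexity at almost every direction, and a formula for the Liouville measure of the set of minimal geodesics. We also strengthen both parts of the main theorem of Klempnauer and Schröder at every irrational direction. A bounded invariant density replaces their $C^3$ KAM torus, and the optimal flatness exponent $1/2$ replaces their exponent $1/4$.

## 1. Introduction

Let $F$ be a smooth Finsler metric on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, not necessarily reversible, with fundamental tensor $g=\frac12\partial_v^2F^2>0$. Let $\sigma$ be its stable norm and $\beta=\frac12\sigma^2$. We write $a^\perp=(-a_2,a_1)$ and $a\wedge b=a^\perp\cdot b$.

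A *direction* is a Euclidean unit vector $\xi$. Let $\mathcal M(\xi)$ be the set of $F$-unit vectors tangent to minimal geodesics with asymptotic direction $\xi$, and put $\mathcal M=\bigcup_\xi\mathcal M(\xi)$. If $\xi$ has irrational slope, then $\sigma$ is differentiable at $\xi$ (Mather [Ma1], Bangert [Ba2]), and $\mathcal M(\xi)$ carries a unique invariant probability $\mu_\xi$, the Mather measure. For such $\xi$ put
$$D_\xi(h)=\sigma(h)-\nabla\sigma(\xi)\cdot h .$$
Thus $D_\xi(\xi+v)$ is the first-order Taylor remainder of $\sigma$. Let $\underline r(\xi)$ and $\overline r(\xi)$ be the lower and upper limits of $2D_\xi(\xi')/(\xi\wedge\xi')^2$ as $\xi'\to\xi$ in $S^1$. We have
$$\beta(\xi+v)-\beta(\xi)-\nabla\beta(\xi)\cdot v=\tfrac12\big(\sigma(\xi+v)-\sigma(\xi)\big)^2+\sigma(\xi)D_\xi(\xi+v).$$
So the left side is at least a positive multiple of $|v|^2$ exactly when $\underline r(\xi)>0$. We then call $\beta$ *strongly convex at $\xi$*. It is at most a multiple of $|v|^2$ exactly when $\overline r(\xi)<\infty$.

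### Known results

The main theorem of Klempnauer and Schröder [KS] says the following for irrational $\xi$.

1. If $\mathcal M(\xi)$ is a $C^3$ KAM torus, then $0<\underline r(\xi)\le\overline r(\xi)<\infty$. A $C^k$ KAM torus is an invariant $C^k$ torus on which the flow is $C^k$-conjugate to a linear flow.
2. Suppose that $\mathcal M(\xi)$ is uniformly hyperbolic and that every nontrivial homotopy class contains only one shortest closed geodesic. Then every ray from the origin contains a sequence $v_n\to0$ with $D_\xi(\xi+v_n)\le C|v_n|^{1/4}\exp(-\lambda|v_n|^{-1/4})$.

Shi and Xue [SX] recently proved Aubry's completeness conjecture for twist maps, with a version for stable norms. If the Mather sets over a whole interval of classes form a uniformly hyperbolic set, then the devil's staircase is complete there. Their proof gives exponential flatness at rational rotation numbers without a uniqueness assumption. They also show that the staircase is incomplete if a set of Diophantine rotation numbers of positive measure carries $C^2$ KAM circles.

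These results all assume either a smooth conjugacy or uniform hyperbolicity. I know of no earlier converse, and of no description of the second derivative for a general metric.

### New results

Let $\pi$ be the projection to $\mathbb T^2$. The support of $\mu_\xi$ is the graph of a vector field $X_\xi$ over a closed set $M_\xi\subset\mathbb T^2$. If $\pi_*\mu_\xi=\rho_\xi\,dx$, define
$$I(\xi)=\sigma(\xi)^3\int_{M_\xi}\frac{\rho_\xi(x)^3}{\det g(x,X_\xi(x))}\,dx\in(0,\infty].$$
If $\pi_*\mu_\xi$ is not absolutely continuous, put $I(\xi)=\infty$.

Regard $\sigma|_{S^1}$ as a function of the angle. The distributional Hessian of $\sigma$ is determined by the positive measure $\mathcal S=\sigma+\sigma''$ on $S^1$, whose atoms are the corners of $\sigma$. Let $\mathcal L$ be the Liouville measure on the unit tangent bundle, so that its total mass is $2\pi\,\mathrm{Area}$ in the Riemannian case.

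**Theorem A.** *For every smooth Finsler metric on $\mathbb T^2$, the function $1/I$ is bounded, and*
$$\mathcal S=\sum_{\xi\ \mathrm{rational}}\mathcal S(\{\xi\})\,\delta_\xi+\frac{d\xi}{I(\xi)},\tag{1}$$
$$\mathcal L|_{\mathcal M}=\int_{S^1}\sigma(\xi)\,\mu_\xi\,\frac{d\xi}{I(\xi)}.\tag{2}$$
*For almost every $\xi$ we have $\underline r(\xi)=\overline r(\xi)=1/I(\xi)$. In particular, for almost every $\xi$, the function $\beta$ is strongly convex at $\xi$ if and only if $\pi_*\mu_\xi$ has a density in $L^3$.*

By (1) and (2), the stable norm determines the Liouville measure of the set of minimal geodesics. For a Riemannian metric, writing $\pi_*\mu_\xi=f_\xi\,d\mathrm{vol}$, the formula reads
$$\det D^2\beta(\xi)=\Big(\int f_\xi^3\,d\mathrm{vol}\Big)^{-1}\quad\text{for almost every }\xi,\tag{3}$$
with right side zero if there is no $L^3$ density.

The next two theorems hold at every irrational direction. They strengthen statements 1 and 2 respectively.

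**Theorem B.** *Let $\xi$ be irrational and suppose $\pi_*\mu_\xi=\rho\,dx$.*

* *(a) If $\rho$ is bounded, then $\underline r(\xi)>0$. If $\rho$ is continuous, then $\underline r(\xi)\ge1/I(\xi)$.*
* *(b) If $1/\rho\in L^1(\mathbb T^2)$, then $\overline r(\xi)\le1/I(\xi)$.*
* *(c) If $\mathcal M(\xi)$ is a $C^1$ KAM torus, then $\underline r(\xi)=\overline r(\xi)=1/I(\xi)\in(0,\infty)$.*

Let $p_n/q_n$ be the convergents of the slope of $\xi$. Put $z_n=\pm(q_n,p_n)$, with the sign chosen so that $z_n/|z_n|\to\xi$. Let $\chi(\xi)\ge0$ be the top Lyapunov exponent of $\mu_\xi$.

**Theorem C.** *Let $\xi$ be irrational.*

* *(a) If $\operatorname{supp}\mu_\xi$ is uniformly hyperbolic, then $-\log D_\xi(z_n)\asymp q_{n+1}$ as $n\to\infty$. There is $\lambda>0$ such that every ray from the origin contains a sequence $0\ne v_n\to0$ with*
$$D_\xi(\xi+v_n)\le\exp(-\lambda|v_n|^{-1/2}).$$
*If moreover the slope is badly approximable, then $-\log D_\xi(\xi+t\xi^\perp)\asymp|t|^{-1/2}$ as $t\to0$.*
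* *(b) If $\chi(\xi)>0$, then $D_\xi(z_n)=O(q_{n+1}^{-A})$ for every $A>0$.*
* *(c) In all cases, $\limsup_n\big(-\log D_\xi(z_n)\big)/\sigma(z_{n+1})\le6\chi(\xi)$.*

Generic metrics have an open dense set of uniformly hyperbolic directions [KS], and such a set contains badly approximable ones. So the exponent $1/2$ is optimal. Part (c) is a converse: exponential decay of $D_\xi(z_n)$ in $q_{n+1}$ forces a positive Lyapunov exponent.

The *staircase* of $F$ is the angle of the outer normal to the dual unit circle of $\sigma$, as a function of arc length. It is *complete* over an arc $U$ of directions if its derivative vanishes at almost every point whose normal lies in $U$.

**Corollary D.** *Let $U\subset S^1$ be an open arc.*

* *(a) The following are equivalent:*
  * *the staircase is complete over $U$;*
  * *$\mathcal S|_U$ is purely atomic;*
  * *$I=\infty$ almost everywhere on $U$;*
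  * *$\bigcup_{\xi\in U}\mathcal M(\xi)$ has Liouville measure zero.*
* *(b) These conditions hold if $\chi(\xi)>0$ for almost every $\xi\in U$.*
* *(c) If $\sigma$ is differentiable on $U$, then it is $C^{1,1}$ on $U$.*
* *(d) For a Riemannian metric, $\det D^2\beta\le\mathrm{Area}^2$ almost everywhere. Equality holds on a set of positive measure only if the metric is flat.*

For smooth data, (a) and (b) contain the completeness and incompleteness theorems of [SX]. Section 7 gives the passage to twist maps.

The equivalence in Theorem A holds almost everywhere, and I do not prove that the Mather sets with $L^3$ density are full tori. So the problem in [KS] of characterising KAM tori at each irrational direction is not settled here. For special rotation numbers, smooth twist maps can have Aubry–Mather Cantor sets of positive length [W].

**Sources of ideas.** Lemma 3 is a form of the $L^2$ estimate of Evans and Gomes [EG]. The ordering of weak KAM solutions and their dependence on the cohomology class were studied by Bangert [Ba2] and by Arnaud and Zavidovique [AZ1, AZ2]. Bounding $D_\xi$ by closing up exponentially close orbits is in the spirit of [KS, SX]. Theorem A was suggested by the analogy with Kotani theory and the Deift–Simon inequality [DS].

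## 2. Preliminaries

We identify covectors with vectors, and subsets of $\mathbb T^2$ with their lifts. The Finsler distance on $\mathbb R^2$ is $d$. Geodesics have unit speed, and $\Phi^t$ is the geodesic flow. The letters $C$ and $\kappa$ denote large and small positive constants.

We use the following classical facts. See [Ba1, Ba2, Ma1, Ma2], and [Sc] for non-reversible metrics.

* **(F1)** The unit circle of $\sigma$ contains no segment, and $\sigma$ is differentiable at irrational directions.
* **(F2)** Each lifted minimal geodesic stays within a uniformly bounded distance of a straight line. Shortest closed geodesics in the class $z$ are minimal and have length $\sigma(z)$. If $\xi_n\to\xi$, then all limit points of $\mathcal M(\xi_n)$ lie in $\mathcal M(\xi)$.
* **(F3)** The recurrent vectors of $\mathcal M(\xi)$ lie on a Lipschitz graph over a closed subset of $\mathbb T^2$. For irrational $\xi$, the invariant probability $\mu_\xi$ is unique, and $\int v\,d\mu_\xi=\xi/\sigma(\xi)$.

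By (F2) and (F3), $\mu_\xi$ depends weakly continuously on the irrational direction $\xi$.

**The dual circles.** Let $\Gamma$ be the boundary of the convex body with support function $\sigma$. By (F1) it is a $C^1$ curve. Parametrise it periodically and counterclockwise by arc length, $s\mapsto c_s$. Its outer normal is $\xi_s=e^{i\phi(s)}$, where the staircase $\phi$ is continuous and nondecreasing. We have $\dot c_s=\xi_s^\perp$, and $\mathcal S$ is the image of arc length on $\Gamma$ under the normal map.

Let $E=\{s:\xi_s\text{ is irrational}\}$. Each irrational direction comes from exactly one $s$ per period, and then $c_s=\nabla\sigma(\xi_s)$. We abbreviate a subscript $\xi_s$ to $s$.

For irrational $\xi=e^{ia}$ we have $D_\xi(e^{ib})=\int_a^b\sin(b-t)\,d\mathcal S(t)$. Hence
$$\underline r=\overline r=d\mathcal S/d\xi\quad\text{almost everywhere.}\tag{4}$$

The dual unit circle $\Gamma_x$ of $F(x,\cdot)$ consists of the points $F_v(x,e)$, $e\in S^1$. At such a point the outer normal is $e$, and the radius of curvature is
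$$R(x,e)=F_{vv}(x,e)[e^\perp,e^\perp]=\det g(x,e)/F(x,e)^3 .$$
Let $p=F_v(x,e)$ and $p'=F_v(x,e')$ be at arc distance $a$. Then $(p-p')\cdot e\ge0$, and uniformly as $|e-e'|\to0$,
$$(p-p')\cdot e=(1+o(1))\frac{a^2}{2R(x,e)}=(1+o(1))\frac{R(x,e)}2(e\wedge e')^2.\tag{5}$$

**The current and its stream function.** For irrational $\xi$, define the vector measure
$$T_\xi=\sigma(\xi)X_\xi\,\pi_*\mu_\xi=e_\xi|T_\xi|,\qquad e_\xi=X_\xi/|X_\xi| .$$
It is divergence free, and its integral is $\xi$. We identify absolutely continuous measures with their densities. Then
$$I(\xi)=\int\frac{|T_\xi|^3}{R(x,e_\xi)}\,dx .$$
In all cases $I(\xi)$ is the supremum of $3\int f^2R^{-1/3}d|T_\xi|-2\int f^3dx$ over continuous $f\ge0$. So $I$ is lower semicontinuous on the irrational directions, hence Borel. Since $\int\rho_\xi^3\,dx\ge1$, the function $1/I$ is bounded.

The lifted geodesics of $\operatorname{supp}\mu_\xi$ are called *leaves*. They are disjoint properly embedded lines, ordered from right to left. Since $T_\xi$ is divergence free, there is a function $\theta=\theta_\xi$ on $\mathbb R^2$ with
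$$\nabla\theta=T_\xi^\perp,\qquad\theta(x+k)=\theta(x)+\xi\wedge k\quad(k\in\mathbb Z^2).$$
The difference $\theta(y)-\theta(x)$ is the signed flux of $T_\xi$ carried by the leaves between $x$ and $y$. No single leaf carries flux, because a non-closed orbit has $\mu_\xi$-measure zero. So $\theta$ is continuous, and we normalise $\theta(0)=0$.

The function $\theta$ is constant on each leaf and on each strip complementary to $M_\xi$, and it is nondecreasing from right to left. In particular, the sets $\{\theta<a\}$ and $\{\theta>a\}$ are connected, and the translates $\gamma+k$ of a leaf are ordered by the numbers $\xi\wedge k$.

**Weak KAM solutions.** A *solution of class $c\in\Gamma$* is a function $u:\mathbb R^2\to\mathbb R$ such that

* $u(0)=0$ and $u(x+k)=u(x)+c\cdot k$ for $k\in\mathbb Z^2$;
* $u(y)-u(x)\le d(x,y)$;
* from every point there starts a *calibrated ray*, that is, a geodesic $\gamma:[0,\infty)\to\mathbb R^2$ with $u(\gamma(t))=u(\gamma(0))+t$.

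Solutions exist for all $c\in\Gamma$. This is the weak KAM theorem [Fa], applied to a Tonelli Lagrangian equal to $F^2/2$ outside a small neighbourhood of the zero section.

Solutions are equi-Lipschitz and satisfy $|u(x)-c\cdot x|\le C$. Limits of solutions are solutions, and limits of their calibrated rays are calibrated. Calibrated curves minimise length, so they have no corners. A solution $u$ of class $c_s$ has two further properties.

* **(W1)** Its calibrated rays have asymptotic direction $\xi_s$. Indeed, every limit point $h$ of $\gamma(t)/t$ satisfies $\sigma(h)\le1=c_s\cdot h$.
* **(W2)** If $s\in E$, all leaves of $M_s$ are calibrated. Indeed, the continuous function $1-u(\gamma_v(1))+u(\gamma_v(0))\ge0$ has $\mu_s$-integral zero. Since there are no corners, a calibrated ray that meets a leaf lies in that leaf. Therefore $\theta_s$ is constant along every calibrated ray.

For each $s\in E$, fix a solution $u_s$ of class $c_s$. Choose a calibrated ray $\gamma$ from each $x$, in a periodic and Borel way, and put $p_s(x)=F_v(x,\dot\gamma(0))\in\Gamma_x$. On $M_s$ we have $p_s=F_v(x,e_s)$.

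For $y=\gamma(\varepsilon)$ with $\varepsilon$ small, the function $u_s(y)-d(\cdot,y)$ touches $u_s$ from below at $x$ and has gradient $p_s(x)$ there. So $p_s(x)$ is a subgradient of $u_s$ at every $x$, and $p_s=\nabla u_s$ almost everywhere.

## 3. Dependence on the cohomology class

**Lemma 1.** *If $s'\to s$ in $E$, then $(u_{s'}-u_s)/(s'-s)\to\theta_s$ locally uniformly. Consequently $(p_{s'}-p_s)/(s'-s)\to T_s^\perp$ as distributions on $\mathbb T^2$.*

*Proof.* We treat $s_n\downarrow s$; the other side is symmetric. Write $u=u_s$, $u_n=u_{s_n}$, $\theta=\theta_s$, $\xi=\xi_s$ and $w_n=u_n-u$. The function $w_n$ is nondecreasing along $u_n$-calibrated rays and nonincreasing along $u$-calibrated rays.

*Claim: if $x_n\to x$, $y_n\to y$ and $\theta(x)<\theta(y)$, then $w_n(x_n)\le w_n(y_n)$ for large $n$.*

Let $\alpha_n$ be a $u_n$-calibrated ray from $x_n$. Any subsequential limit of $\alpha_n$ is calibrated by some solution of class $c_s$. By (W2), $\theta\circ\alpha_n\to\theta(x)$ uniformly on bounded intervals. On the other hand $\xi\wedge\xi_{s_n}>0$, so for fixed $n$, (W1) gives $\theta(\alpha_n(t))\to+\infty$ as $t\to\infty$.

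Define a unit speed curve $\zeta_n:\mathbb R\to\mathbb R^2$ with $\zeta_n(0)=y_n$ as follows. It runs along a leaf up to a point of $M_s$ nearest to $y_n$, then straight to $y_n$, and then along a $u$-calibrated ray. The straight part has bounded length, and $\theta\equiv\theta(y_n)$ on $\zeta_n$.

The curve $\zeta_n$ lies in a straight strip and joins its two ends. It therefore separates the two half-planes outside that strip. Hence it separates the connected sets $\{\theta<\theta(y_n)\}$ and $\{\theta>\theta(y_n)\}$. So $\alpha_n(t_n)=\zeta_n(\tau_n)$ for some $t_n,\tau_n$, and necessarily $t_n\to\infty$.

Now $u_n(\alpha_n(t_n))=u_n(x_n)+t_n\to\infty$. For $\tau\le0$ and large $n$, however,
$$u_n(\zeta_n(\tau))\le u(\zeta_n(\tau))+C(s_n-s)|\tau|+C\le C',$$
because $u(\zeta_n(\tau))\le C-|\tau|$. Thus $\tau_n>0$ for large $n$, and $w_n(x_n)\le w_n(\alpha_n(t_n))\le w_n(y_n)$. This proves the claim.

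Let now $x_n\to x$ and $y_n\to y$ be arbitrary. Take $k\in\mathbb Z^2$ with $\xi\wedge k>\theta(x)-\theta(y)$. The claim, applied to $x_n$ and $y_n+k$, gives $w_n(x_n)-w_n(y_n)\le(c_{s_n}-c_s)\cdot k$. Hence
$$\limsup_n\frac{w_n(x_n)-w_n(y_n)}{s_n-s}\le\xi\wedge k .$$
The numbers $\xi\wedge k$ are dense in $\mathbb R$, so this upper limit is at most $\theta(x)-\theta(y)$. Exchange the two sequences to get the matching lower limit, and take $y_n=0$. ∎

Minimal rays from $x$ with different asymptotic directions do not meet again. So their initial vectors have the same cyclic order as their asymptotic directions. Thus $s\mapsto p_s(x)$, $s\in E$, goes once counterclockwise around $\Gamma_x$ per period. Lift it to an increasing function
$$\ell_x:E\to\mathbb R,$$
using arc length on $\Gamma_x$, normalised to vanish at one fixed point of $E$.

Let $N_s\supset M_s$ be the union of the complete $u_s$-calibrated geodesics. It is compact in $\mathbb T^2$. From a point of $N_s$ there is only one $u_s$-calibrated ray, since there are no corners. Hence $p_s|_{N_s}$ is continuous.

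**Lemma 2.** *Let $s_n\to s$ in $E$. Every neighbourhood of $N_s$ contains $M_{s_n}$ for large $n$. If $x_n\to x\in N_s$, then $p_{s_n}(x_n)\to p_s(x)$ and $\ell_{x_n}(s_n)-\ell_{x_n}(s)\to0$.*

*Proof.* By Lemma 1, $u_{s_n}\to u_s$. So limits of $u_{s_n}$-calibrated curves are $u_s$-calibrated. This gives the first assertion and the convergence $p_{s_n}(x_n)\to p_s(x)$. Likewise $p_s(x_n)\to p_s(x)$.

Suppose the arc corresponding to the parameters between $s$ and $s_n$ does not shrink. Then along a subsequence its complement shrinks to $p_s(x)$. That complement contains $p_t(x_n)$ for any fixed $t\in E$ with $\xi_t\ne\xi_s$. So the ray with initial covector $p_s(x)$ is also $u_t$-calibrated, contradicting (W1). ∎

**Lemma 3.** *For $s,t\in E$,*
$$D_{\xi_t}(\xi_s)=(c_s-c_t)\cdot\xi_s=\int(p_s-p_t)\cdot e_s\,d|T_s| .$$

*Proof.* Let $\gamma$ be a leaf of $M_s$. Since $p_t$ is everywhere a subgradient, the Lipschitz function $u_t\circ\gamma$ has derivative $p_t(\gamma)\cdot\dot\gamma$ wherever it is differentiable. The function $u_t(x)-c_t\cdot x$ is periodic and $\mu_s$ is invariant, so $\int p_t\cdot dT_s=c_t\cdot\xi_s$. Subtract this from the same identity with $t=s$. ∎

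Fix an irrational $\xi$ and let $\xi'\to\xi$ through irrational directions. Write $T,e$ and $T',e'$ for the corresponding objects. By Lemma 2, $e'-e\to0$ uniformly on $M_\xi\cap M_{\xi'}$. So Lemma 3 and (5) give
$$2D_\xi(\xi')\ge(1-o(1))\int_{M_\xi}R(x,e)\,(e\wedge e')^2\,d|T'| .\tag{6}$$

## 4. Proof of Theorem A

### 4.1. The upper bound in (1)

Let $\nu_x$ be the Stieltjes measure of the function $t\mapsto\inf\{\ell_x(s):s\in E,\ s>t\}$. For $s<s'$ in $E$,
$$\nu_x((s,s'))\le\ell_x(s')-\ell_x(s)\le\nu_x([s,s']).\tag{7}$$
Define the Borel function
$$G(x,s)=\liminf_{n\to\infty}\tfrac n2\,\nu_x\big((s-\tfrac1n,s+\tfrac1n)\big).$$
By the differentiation theorems for measures [Ru, Ch. 7], the absolutely continuous part of $\nu_x$ is $G(x,s)\,ds$, and its singular part is carried by $\{G(x,\cdot)=\infty\}$.

**Proposition 4.** *For almost every $s\in E$ we have $|T_s|\le G(\cdot,s)\,dx$ and $I(\xi_s)\le\phi'(s)$.*

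*Proof.* Consider two locally finite measures on $\mathbb T^2\times\mathbb R$:
$$\mathfrak m=|T_s|(dx)\,\mathbf 1_E(s)\,ds,\qquad\nu=\nu_x(ds)\,dx .$$

*Step 1: $\mathfrak m\le\nu$.* Let $f>0$ be continuous on $\mathbb T^2$, and put $\nu^f=\int f(x)\nu_x\,dx$, a measure on $\mathbb R$. Every $s\in E$ is a limit from the right of points $s'\in E$. Lemma 1, lower semicontinuity of total variation, and (7) give
$$\int f\,d|T_s|\le\liminf_{s'\downarrow s}\int f\,\frac{|p_{s'}-p_s|}{s'-s}\,dx\le\liminf_{s'\downarrow s}\frac{\nu^f([s,s'])}{s'-s}.$$
For almost every $s$, the right side is the density of the absolutely continuous part of $\nu^f$. So $\int_{\mathbb T^2\times A}f\,d\mathfrak m\le\int_{\mathbb T^2\times A}f\,d\nu$ for all Borel sets $A$. Hence $\mathfrak m\le\nu$.

*Step 2: for almost every $s\in E$,*
$$\int\frac{G(x,s)^2}{R(x,e_s)}\,d|T_s|(x)\le\phi'(s)<\infty.\tag{8}$$
Let $s\in E$ be a density point of $E$ at which $\phi$ is differentiable. Choose $s_n^\pm\in E$ with $s_n^-<s-\frac1n$, $s_n^+>s+\frac1n$ and $n|s_n^\pm-s|\to1$. Put
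$$h_n=n^2\big[(p_s-p_{s_n^+})\cdot e_s+(p_s-p_{s_n^-})\cdot e_s\big]\ge0\quad\text{on }M_s .$$
We have $(c_s-c_t)\cdot\xi_s=\int_s^t\sin(\phi(\tau)-\phi(s))\,d\tau$. So Lemma 3 gives $\int h_n\,d|T_s|\to\phi'(s)$.

Fix $x\in M_s$ and put $a_n^\pm=|\ell_x(s_n^\pm)-\ell_x(s)|$. By Lemma 2, $a_n^\pm\to0$. By (5) and (7),
$$\liminf_n h_n(x)=\liminf_n\frac{n^2\big((a_n^+)^2+(a_n^-)^2\big)}{2R}\ge\liminf_n\frac{n^2(a_n^++a_n^-)^2}{4R}\ge\frac{G(x,s)^2}{R}.$$
Fatou's lemma gives (8).

*Step 3.* By (8), $\mathfrak m$ is carried by $\{G<\infty\}$. On that set $\nu$ equals $G\,dx\,ds$. So Step 1 gives $\mathfrak m\le G\,dx\,ds$. Testing against a countable dense family of continuous functions, we get $|T_s|\le G(\cdot,s)\,dx$ for almost every $s\in E$. Substituting this into (8) gives $I(\xi_s)\le\phi'(s)$. ∎

Let $A$ be a Borel set of irrational directions, and let $\tilde A$ be its preimage in one period. Since $\phi$ is continuous and monotone,
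$$\int_AI\,d\mathcal S=\int_{\tilde A}I(\xi_s)\,ds\le\int_{\tilde A}\phi'(s)\,ds\le|A| .$$
Hence $\mathcal S\le d\xi/I(\xi)$ on the irrational directions. In particular $\mathcal S$ has no singular continuous part.

### 4.2. The lower bound in (1)

The graph of $I$ over $\{I<\infty\}$ has at most countably many isolated points. So for all but countably many $\xi$ with $I(\xi)<\infty$, there is a sequence of irrational directions $\xi'\to\xi$, $\xi'\ne\xi$, with $I(\xi')\to I(\xi)$.

The fields $T$ and $T'$ are in $L^3$ and divergence free. Their Fourier coefficients at $k\ne0$ are both parallel to $k^\perp$. So Parseval's identity gives $\int T\wedge T'\,dx=\xi\wedge\xi'$. By Cauchy–Schwarz,
$$(\xi\wedge\xi')^2\le\int\frac{|T|^2|T'|}{R(x,e)}\,dx\cdot\int_{M_\xi}R(x,e)(e\wedge e')^2|T'|\,dx .$$
On $M_\xi\cap M_{\xi'}$ we have $R(x,e)/R(x,e')\to1$ uniformly. By Hölder's inequality, the first factor is therefore at most $(1+o(1))I(\xi)^{2/3}I(\xi')^{1/3}$. Now (6) gives $\overline r(\xi)\ge1/I(\xi)$.

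Together with (4) and §4.1, this proves (1) and the almost everywhere statements of Theorem A.

### 4.3. Proof of (2)

Under the map $v\mapsto F_v(x,v)$, the measure $\mathcal L$ becomes $dx\otimes(p\wedge dp)$. So $|v|\mathcal L$ becomes $dx$ times arc length on $\Gamma_x$.

Each $\mathcal M(\xi)$ is $\mathcal L$-null, by (F3) and Poincaré recurrence. So the distribution of the asymptotic direction under $|v|\mathcal L|_{\mathcal M}$ corresponds to a non-atomic periodic measure $\tau$ carried by $E$. The conditional measures of $\mathcal L|_{\mathcal M}$ on the sets $\mathcal M(\xi_s)$ are invariant, hence equal to $\mu_s$. Put
$$b(s)=|T_s|(\mathbb T^2)=\sigma(\xi_s)\int|v|\,d\mu_s .$$
In view of (1), formula (2) is equivalent to $\tau=b(s)\,ds$ on $E$. Both measures are non-atomic and carried by $E$, so it suffices to consider intervals with endpoints in $E$.

*Lower bound.* Let $s<s'$ in $E$ be less than a period apart. Let $Z_x\subset\Gamma_x$ be the closure of $\{p_t(x):t\in E\cap[s,s']\}$. The range of a monotone function has measure at least the integral of its derivative. So $Z_x$ has length at least $\int_s^{s'}G(x,t)\,dt$.

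Every element of $Z_x$ is the initial covector of a minimal ray with direction $\xi_t$, for some $t\in[s,s']$. The set of initial vectors of minimal rays is closed and forward invariant. Almost all of its points are recurrent, and hence lie in $\mathcal M$. By Proposition 4,
$$\tau([s,s'])\ge\int_{\mathbb T^2}\int_s^{s'}G(x,t)\,dt\,dx\ge\int_{E\cap[s,s']}b(t)\,dt .$$

*Upper bound.* Fix $s\in E$ and a small $\varepsilon>0$. Choose a smooth Euclidean unit field $e$ near $N_s$ that is $\varepsilon$-close on $N_s$ to the direction of the calibrated ray.

By Lemma 2, there is a neighbourhood $V$ of $N_s$ with the following property. For $x\in V$ and $s'>s$ in $E$ close to $s$, all normals to the arc from $p_s(x)$ to $p_{s'}(x)$ are $2\varepsilon$-close to $e(x)$. Thus
$$(1-2\varepsilon)\big(\ell_x(s')-\ell_x(s)\big)\le e^\perp\cdot(p_{s'}-p_s)\quad\text{on }V .$$
Take $\psi\in C_c^\infty(V,[0,1])$ equal to $1$ near $N_s$. For $s'$ close to $s$ and $t\in E\cap[s,s']$, the vectors of $\operatorname{supp}\mu_t$ lie over $\{\psi=1\}$, and their covectors $p_t(x)$ lie in the arc above. By Lemma 1,
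$$(1-2\varepsilon)\frac{\tau([s,s'])}{s'-s}\le\int\psi\,e^\perp\cdot\frac{p_{s'}-p_s}{s'-s}\,dx\longrightarrow\int\psi\,e\cdot dT_s\le b(s).$$
The same argument applies to the left of $s$. So the upper derivative of $\tau$ is at most $b(s)$ at every point of $E$. Since $\tau$ is carried by $E$, it has no singular part, and $\tau\le b\,ds$. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Write $T,e,X,\theta,p$ for the objects attached to $\xi$, and $R=R(x,e)$.

**(a)** Since $|\nabla\theta|=|T|$ is bounded, $\theta$ is Lipschitz. Let $\Lambda(x)$ be the limit of its Lipschitz constants on balls shrinking to $x$. The function $\Lambda$ is bounded and upper semicontinuous, and it vanishes off $M_\xi$. It equals $|T|$ if $\rho$ is continuous.

Let $\gamma'$ be a leaf for another irrational direction $\xi'$. Since $\theta$ is constant on the leaves of $M_\xi$ and locally constant off $M_\xi$,
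$$\Big|\frac d{dt}\theta(\gamma')\Big|\le\Lambda(\gamma')\,|e(\gamma')\wedge\dot\gamma'|\quad\text{for almost every }t,$$
where the right side means zero off $M_\xi$. Averaging against $\mu_{\xi'}$ gives
$$|\xi\wedge\xi'|\le\int_{M_\xi}\Lambda\,|e\wedge e'|\,d|T'| .$$
By Cauchy–Schwarz and (6),
$$(\xi\wedge\xi')^2\le(2+o(1))\,D_\xi(\xi')\int_{M_\xi}\frac{\Lambda^2}{R}\,d|T'| .$$
The function $\mathbf 1_{M_\xi}\Lambda^2/R$ is upper semicontinuous, and $|T'|\to|T|$ weakly as $\xi'\to\xi$. Irrational directions are dense and $D_\xi$ is continuous, so
$$\underline r(\xi)\ge\Big(\int\frac{\Lambda^2}R\,d|T|\Big)^{-1}.$$
Both assertions follow.

**(b)** Here $M_\xi=\mathbb T^2$, so $X$ is a Lipschitz vector field with a uniquely ergodic flow.

Let $Z\in L^1$ be divergence free with mean $h$. Mollifying $u_s$ shows that $c_s\cdot h=\int p_s\cdot Z\,dx\le\int F(x,Z)\,dx$ for all $s\in E$. The points $c_s$, $s\in E$, accumulate at every extreme point of the dual ball, so $\sigma(h)\le\int F(x,Z)\,dx$. Hence
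$$D_\xi(h)\le\int\big(F(x,Z)-p\cdot Z\big)\,dx .$$

Take $Z=T+tY$, where $Y=(\xi+\nabla\psi)^\perp$ and $\psi\in C^\infty(\mathbb T^2)$. Then $h=\xi+t\xi^\perp$. The integrand is at most $Ct^2|Y|^2/|T|$. This follows from Taylor's formula where $|tY|\le|T|/2$, and from the Lipschitz bound on $F$ elsewhere. Since $1/|T|\in L^1$, dominated convergence gives
$$\overline r(\xi)\le\int\big(e\cdot(\xi+\nabla\psi)\big)^2\frac R{|T|}\,dx .$$

In the Hilbert space $L^2(R|T|^{-1}dx)$, let $f$ be the element of least norm in the closure of $\{e\cdot(\xi+\nabla\psi)\}$. Then $\overline r(\xi)\le\|f\|^2$, and $f$ is orthogonal to every $e\cdot\nabla\psi$.

So the $L^1$ field $fR|T|^{-1}e$ is divergence free. It is parallel to the Lipschitz field $X$, so it equals $X$ times an invariant signed measure. By unique ergodicity it equals $aT$ for a constant $a$. Now
$$\|f\|^2=\langle f,e\cdot\xi\rangle=a\int T\cdot\xi\,dx=a .$$
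If $a\ne0$, then $f=a|T|^2/R$, so also $\|f\|^2=a^2I(\xi)$, and $a=1/I(\xi)$. In either case $\|f\|^2\le1/I(\xi)$.

**(c)** All vectors of a KAM torus are recurrent. By (F3), $\pi$ is bi-Lipschitz on this $C^1$ torus, so it maps the torus $C^1$-diffeomorphically onto $\mathbb T^2$. Thus $\pi_*\mu_\xi$ is the image of Haar measure under a $C^1$ diffeomorphism. Its density is continuous and positive, so (a) and (b) apply. ∎

## 6. Proof of Theorem C

Write $z=z_n$, $q=q_{n+1}$ and $c=\nabla\sigma(\xi)$, with $n$ large. We use three standard properties of convergents:

* the numbers $\xi\wedge z_n$ alternate in sign and decrease in modulus;
* $|\xi\wedge z|\asymp1/q$ and $|z_n\wedge z_{n+1}|=1$;
* $|\xi\wedge k|\ge|\xi\wedge z|$ for all $k\in\mathbb Z^2$ with $0<|k|<q$.

### 6.1. The upper bounds

For a point $x$ on a leaf $\gamma$, put $W(x)=\min\{1,\operatorname{dist}(x,\gamma+z)\}$. This is a periodic function on $M_\xi$.

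**Lemma 5.** *There are $C,\kappa>0$, independent of $n$, such that every parametrised leaf satisfies*
$$\sum_{0\le j\le\kappa q}W(\gamma(j))^2\le C .$$
*In particular $\int W^2\,d\pi_*\mu_\xi\le C'/q$.*

*Proof.* Let $\Omega$ be the open strip between $\gamma$ and $\gamma+z$. Translates of $\gamma$ are ordered by $\xi\wedge k$. So $\Omega\cap(\Omega+k)=\emptyset$ for $0<|k|<q$.

Minimal geodesics have uniformly bounded Euclidean curvature and are uniformly bi-Lipschitz embeddings of $\mathbb R$. Hence there is $r_0\in(0,\frac12)$ such that $\Omega$ contains an open disc of radius $r_0W(\gamma(j))$ tangent to $\gamma$ at $\gamma(j)$. These discs overlap with bounded multiplicity.

For small $\kappa$, the union of the discs with $0\le j\le\kappa q$ has diameter less than $q$. So it injects into $\mathbb T^2$ and has area at most $1$. The last assertion follows by invariance of $\mu_\xi$. ∎

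Along a leaf $\gamma$, take small discs of uniform size in the unit tangent bundle, centred at $\dot\gamma(j)$ and orthogonal to the flow. In exponential coordinates, the Poincaré maps between consecutive discs have the form $y\mapsto A_jy+O(|y|^2)$, with uniform bounds. Let $A_{i,j}$ be the linear transition map from time $j$ to time $i$.

We say that $\gamma$ has a *$(B,\lambda)$-dichotomy on $[-m,m]$*, where $B\ge1$, if there are complementary invariant projections $P_j^s,P_j^u$ such that, for $|i|,|j|\le m$,
$$\|A_{i,j}P_j^s\|\le Be^{-\lambda(i-j)}\quad(i\ge j),\qquad\|A_{i,j}P_j^u\|\le Be^{-\lambda(j-i)}\quad(i\le j).$$

**Lemma 6.** *Given $\lambda>0$, there are $C,\delta_0>0$ with the following property. Suppose a leaf $\gamma$ has a $(B,\lambda)$-dichotomy on $[-m,m]$, and $W(\gamma(j))\le\delta\le\delta_0/B$ for $|j|\le m$. Then $D_\xi(z)\le Ce^{-\lambda m/2}$.*

*Proof.* By the Lipschitz graph property, the orbit of $\gamma+z$ crosses the $j$-th disc at a point $y_j$ with $|y_j|\le C\delta$. These points satisfy $y_{j+1}=A_jy_j+O(|y_j|^2)$.

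Apply variation of constants, forward from $-m$ for the stable part and backward from $m$ for the unstable part. This gives
$$|y_i|\le CB\delta\Big(e^{-\lambda(m-|i|)}+\sum_{|j|\le m}e^{-\lambda|i-j|}|y_j|\Big).$$
So $Y=\max_i e^{\lambda(m-|i|)/2}|y_i|$ satisfies $Y\le C'B\delta(1+Y)$. For small $\delta_0$ we get $Y\le1$, and hence $|y_0|\le\varepsilon:=e^{-\lambda m/2}$.

Therefore $|\gamma(t)+z-\gamma(0)|\le C\varepsilon$ for some $t$. Since $\gamma$ is calibrated, $t=-c\cdot z+O(\varepsilon)<0$. The arc $\gamma|_{[t,0]}$, followed by the segment from $\gamma(0)$ to $\gamma(t)+z$, projects to a loop in the class $z$. So $\sigma(z)\le c\cdot z+C\varepsilon$. ∎

*Uniformly hyperbolic case.* All leaves have dichotomies with fixed $B$ and $\lambda$. Take $\delta=\delta_0/B$. By Lemma 5, at most $C/\delta^2$ indices $j\in[0,\kappa q]$ have $W(\gamma(j))>\delta$. So there are $2m+1$ consecutive indices with $W\le\delta$, where $m\ge\kappa' q$. Lemma 6 gives
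$$D_\xi(z_n)\le Ce^{-\kappa'' q_{n+1}}.\tag{9}$$

*Proof of (b).* The Poincaré maps preserve area, so their exponents are $\pm\chi(\xi)$. Put $\lambda=\chi(\xi)/2$ and $\varepsilon=\lambda/(16A)$. By the tempered form of Oseledets' theorem [BP], there are a constant $B_0$ and a set $P$ with $\mu_\xi(P)>0$ such that every leaf with $\dot\gamma(0)\in P$ has a $(B_0e^{\varepsilon m},\lambda)$-dichotomy on $[-m,m]$ for every $m$.

Take $m=\lceil(2A/\lambda)\log q\rceil$ and $\delta=q^{-1/4}$. Then $B_0e^{\varepsilon m}\delta=O(q^{-1/8})$. By Lemma 5 and Chebyshev's inequality, the set of initial vectors for which $W(\gamma(j))>\delta$ for some $|j|\le m$ has measure $O(mq^{-1/2})$. For large $n$ this set does not contain $P$. Lemma 6 then gives $D_\xi(z)\le Cq^{-A}$. ∎

### 6.2. Proof of (c)

Put $w=z_n+z_{n+1}$. Then $w=a_1\xi+a_2z$ with $a_1>0$ and $0<a_2<1$. Since $D_\xi$ is sublinear and vanishes at $\xi$, we get $D_\xi(w)\le D_\xi(z)$.

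Shortest closed geodesics in the classes $z$ and $w$ intersect. Let $\gamma_z,\gamma_w$ be lifts starting at a common point $x$. Put $a=|\dot\gamma_z(0)-\dot\gamma_w(0)|$ and $L=\sigma(z)+\sigma(w)$.

We first shorten the concatenated loop at its corner. For a small fixed $t_0$, the function $y\mapsto d(\gamma_z(-t_0),y)+d(y,\gamma_w(t_0))$ has uniformly bounded second derivatives near $x$. Its gradient at $x$ is $F_v(x,\dot\gamma_z(0))-F_v(x,\dot\gamma_w(0))$, which has norm at least $\kappa a$. So moving the corner saves length at least $\kappa'a^2$. Hence
$$2D_\xi(z)\ge D_\xi(z)+D_\xi(w)-D_\xi(z+w)=L-\sigma(z+w)\ge\kappa'a^2.\tag{10}$$

Next we bound $a$ from below. Let $\Delta=\max_{[0,L]}|\gamma_z-\gamma_w|$. Let $\alpha,\tilde\alpha:[0,L]\to\mathbb R^2$ be the lifts from $x$ to $x+z+w$ of the two concatenations, first $z$ then $w$, and first $w$ then $z$.

By periodicity, $|\alpha-\gamma_z|\le\Delta$ and $|\tilde\alpha-\gamma_w|\le\Delta$. So $|\alpha-\tilde\alpha|\le3\Delta$, and integration by parts gives
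$$1=|z\wedge w|=\Big|\int_\alpha x_1\,dx_2-\int_{\tilde\alpha}x_1\,dx_2\Big|\le CL\Delta .\tag{11}$$

Let $\lambda>\chi(\xi)$. The flow on $\mathcal M(\xi)$ is uniquely ergodic. So the uniform subadditive ergodic theorem [Sr] gives $t_1>0$ with $\|D\Phi^{t_1}\|<e^{\lambda t_1}$ on $\mathcal M(\xi)$, and hence on a neighbourhood of it. By (F2), the orbit of $\gamma_z$ lies arbitrarily close to $\mathcal M(\xi)$ for large $n$.

Iterating $\Phi^{t_1}$, we obtain $\Delta\le Cae^{\lambda L}$, provided $ae^{\lambda L}$ is below a fixed small constant. With (11), this yields $a\ge\kappa e^{-\lambda L}/L$ in all cases. Finally $L\le(3+o(1))\sigma(z_{n+1})$. Now (10) gives (c) on letting $\lambda\downarrow\chi(\xi)$. ∎

### 6.3. Proof of (a)

Estimate (9) and part (c) give $-\log D_\xi(z_n)\asymp q_{n+1}$.

For rays contained in $\mathbb R\xi$, the remainder vanishes near the origin. Any other ray contains, for all large $n$ of one parity, a point $v_n$ with $\xi+v_n\in\mathbb R_{>0}z_n$. Then $v_n\to0$, and
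$$|v_n|\ge|\xi\wedge v_n|\ge\frac{\kappa}{q_nq_{n+1}}\ge\frac\kappa{q_{n+1}^2},\qquad D_\xi(\xi+v_n)\le D_\xi(z_n).$$
So (9) gives the stated bound, with $\lambda$ independent of the ray.

Suppose the slope is badly approximable, and define $t_n$ by $\xi+t_n\xi^\perp\in\mathbb R_{>0}z_n$. The numbers $t_n$ alternate in sign, and $|t_n|\asymp|t_{n+2}|\asymp q_{n+1}^{-2}$. The function $t\mapsto D_\xi(\xi+t\xi^\perp)$ is monotone on each side of $0$. So the two-sided estimate at the points $t_n$ extends to all small $t$. ∎

## 7. Consequences

**Proof of Corollary D.** (a) The last three conditions are equivalent by (1) and (2). We have $\phi'=0$ almost everywhere off $E$, and $\phi'>0$ almost everywhere on $E$ by Proposition 4. So the staircase is complete over $U$ exactly when $\mathcal S$ gives no mass to the irrational directions in $U$.

(b) If $\chi(\xi)>0$, then Theorem C(b) gives $\underline r(\xi)=0$, because $|\xi\wedge z_n|/|z_n|\ge\kappa q_{n+1}^{-2}$. Now apply Theorem A.

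(c) By (1), $\mathcal S|_U$ has a bounded density.

(d) At points of twice differentiability, $\det D^2\beta=\sigma^3(\sigma+\sigma'')$. This gives (3), and Hölder's inequality gives the bound. Equality at an irrational $\xi_s$ where (3) holds forces $f_{\xi_s}$ to be constant. Then $\operatorname{grad}u_s$ is a divergence-free unit field, so $u_s$ is harmonic and smooth. The forms $du_s$ and $*du_s$ are a closed orthonormal coframe, so the metric is flat. ∎

**Twist maps.** Let $H(t,x,p)$ be a smooth time-periodic Tonelli Hamiltonian on the circle, with Lagrangian $L$ and Mather functions $\alpha_L,\beta_L$. This is the setting of [SX]. Fix $k>\max H(\cdot,\cdot,0)$ and a bounded interval of cohomology classes.

Take a smooth convex function $\psi$ that vanishes on $[-N,\infty)$, has $\psi''>0$ on $(-\infty,-N)$, and is superlinear at $-\infty$. The curves
$$\{(h,p):h+\psi(h)+H(t,x,p)=k\}$$
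have positive curvature and enclose the origin. So they are the dual unit circles of a smooth Finsler metric on the $(t,x)$-torus.

The periodic forward weak KAM solutions $w_c$ of $H$ are equi-Lipschitz for $c$ in the chosen interval. For large $N$, the functions $(k-\alpha_L(c))t+cx+w_c$ are therefore solutions for this metric, with the same calibrated curves. Near those curves $F(1,\dot x)=k+L$, and $\sigma(1,\omega)=k+\beta_L(\omega)$ for the corresponding rotation numbers. Formula (1) becomes
$$\beta_L''=(\text{atoms at rationals})+\Big(\iint\frac{\rho_\omega^3}{L_{\dot x\dot x}}\,dt\,dx\Big)^{-1}d\omega .$$
Here $\rho_\omega$ is the density of the projected Mather measure, and the integral is infinite if there is none. So the staircase $\alpha_L'$ is complete over an interval of rotation numbers if and only if almost none of them has an $L^3$ density. This holds in particular when almost all of them have a positive Lyapunov exponent.
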